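\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{neu}{}[section]
\newtheorem{Cor}[neu]{Corollary}
\newtheorem{Prop}[neu]{Proposition}
\newtheorem{Lemma}[neu]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[neu]{Remark}
\newtheorem{Qu}[neu]{Question}
\newtheorem{Def}[neu]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\supp}{\mathrm{supp}\,}
\numberwithin{equation}{section}

\begin{document}
\title[Non-existence of leafwise intersection points]{Leafwise intersection points need not exist\\ in the unrestricted case}
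\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hofer's theorem on leafwise intersection points does not extend from restricted contact type to contact type. In $\R^{2n}$, $n\geq7$, we construct hypersurfaces of contact type which agree with the round sphere outside a thin set, together with Hamiltonian diffeomorphisms of arbitrarily small Hofer norm that have no leafwise intersection point on them. This contradicts a theorem of Dragnev. In the other direction, we prove existence below a spectral threshold for every hypersurface that carries no invariant measure with zero action and zero mean index.
\end{abstract}
\maketitle

\section{Introduction}

Perturb an autonomous Hamiltonian system during a finite interval of time. Moser \cite{M} asked whether some trajectory of a given energy ends up on the orbit that it left. The known answers for perturbations that are small only in Hofer's sense impose a condition on the energy level, usually that of restricted contact type. This paper is about whether the word ``restricted'' can be deleted.

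We work in $\R^{2n}=\C^n$ with coordinates $z_j=q_j+ip_j$, the form $\lambda_0=\frac12\sum(q_jdp_j-p_jdq_j)$ and $\om=d\lambda_0$. Hamiltonian vector fields are given by $i_{X_F}\om=dF$. The Hofer norm $\|\phi\|$ of $\phi\in\Ham_c(\R^{2n})$ is the infimum of $\int_0^1(\max F_t-\min F_t)\,dt$ over the compactly supported Hamiltonians generating $\phi$. A closed hypersurface $\Sigma$ is foliated by the integral curves of its characteristic line $\ker\om|_\Sigma$, which we call leaves. A point $x\in\Sigma$ is a \emph{leafwise intersection point} of $\phi$ if $\phi(x)$ lies on the leaf through $x$.

The hypersurface is of \emph{contact type} if $\om$ has a primitive $\lambda$ near $\Sigma$ that vanishes nowhere on the characteristic line. Equivalently, the Liouville vector field $Y$, defined by $i_Y\om=\lambda$, is transverse to $\Sigma$. It is of \emph{restricted contact type} if $\lambda$ can be defined on all of $\R^{2n}$. In the restricted case Hofer \cite{H} proved that $\phi$ has a leafwise intersection point as soon as $\|\phi\|$ is below the Ekeland--Hofer capacity of $\Sigma$. Kang \cite{K} treated hypersurfaces of contact type, but only for Hamiltonians supported in a symplectization collar of $\Sigma$.

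\begin{Qu}\label{qu}
Let $\Sigma$ be of contact type. Does every $\phi\in\Ham_c(\R^{2n})$ whose Hofer norm is small compared with a symplectic capacity of $\Sigma$ have a leafwise intersection point?
\end{Qu}

An affirmative answer, for the Floer--Hofer capacity $c_{FH}$, is stated in \cite[Theorem 1]{D} and is widely quoted, for instance in \cite{Gi,AF,K}. We show that the answer is negative. Let $S=\{\pi|z|^2=1\}$ be the round sphere of action one, and let $\C^k\subset\C^n$ be the span of the first $k$ coordinates.

\medskip
\noindent\textbf{Theorem A.} \emph{Let $n\geq7$ and $\eps>0$. There are $\phi\in\Ham_c(\R^{2n})$ with $\|\phi\|<\eps$ and a smooth family $\Sigma_\tau\subset\R^{2n}$, $\tau\in[0,1]$, of embedded hypersurfaces diffeomorphic to $S^1\times S^{2n-2}$, with the following properties.
\begin{enumerate}[\rm(i)]
\item Every $\Sigma_\tau$ coincides with $S$ outside the $\eps$-neighborhood of $S\cap\C^5$.
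\item Every $\Sigma_\tau$ is of contact type, and of restricted contact type if $\tau<1$.
\item The map $\phi$ has no leafwise intersection point on $\Sigma_1$.
\end{enumerate}}
\medskip

Thus Hofer's theorem already fails for a hypersurface of contact type that is a $C^\infty$-limit of hypersurfaces of restricted contact type. For small $\eps$, property (i) implies that $\Sigma_1$ contains the Clifford torus $T_{Cl}=\{\pi|z_j|^2=1/n\text{ for all }j\}$. This gives the following.

\begin{Cor}\label{cor}
Let $n\geq7$, and let $\mathfrak c$ be any function on compact subsets of $\R^{2n}$ that is monotone under inclusion and positive on $T_{Cl}$. For every $\delta>0$ there are a closed connected hypersurface $\Sigma$ of contact type and $\phi\in\Ham_c(\R^{2n})$ such that $\|\phi\|<\delta\,\mathfrak c(\Sigma)$ and $\phi$ has no leafwise intersection point on $\Sigma$.
\end{Cor}

The capacity $c_{FH}$ is positive on product tori. This is the estimate by which \cite[Theorem 2]{D} is deduced from \cite[Theorem 1]{D}; see also \cite{He}. Hence \cite[Theorem 1]{D}, which we quote from the arXiv version, is false for $n\geq7$.

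\begin{Rmk}
The map $\phi$ is supported in the ball of radius $4$. After rescaling, the pair $(\Sigma_1,\phi)$ therefore fits into every symplectic manifold of dimension at least $14$. Multiplying $\Sigma_1$ by $k-1$ circles in $\C^{k-1}$ gives counterexamples to \cite[Theorem 1]{D} in every codimension $k$. The required primitives are $\lambda$ and $\lambda+d\theta_j$, where the $\theta_j$ are the angles on the circles.
\end{Rmk}

\begin{Rmk}
Our hypersurface depends on $\eps$. We do not decide whether each individual hypersurface of contact type has some positive threshold for $\|\phi\|$. Theorem A shows that no such threshold can be bounded below in terms of capacities. We also leave open the dimensions below $14$.
\end{Rmk}

The hypersurface $\Sigma_1$ has closed leaves whose action and mean index both vanish. Our second result shows that something of this kind is necessary. For a path in $\Sp(2n)$ starting at the identity, let $\rot$ be the winding, counted in turns, of the complex determinant of its unitary part.

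\begin{Def}
Let $\Sigma=H^{-1}(0)$ be a closed regular level, and let $\mu$ be a probability measure on $\Sigma$ invariant under the flow $\phi_H^t$. Its \emph{action} and \emph{mean index} are
$$
A(\mu)=\int\lambda_0(X_H)\,d\mu,\qquad I(\mu)=\lim_{T\to\infty}\frac1T\int\rot\big(d\phi_H^t(x)\big)_{0\leq t\leq T}\,d\mu(x).
$$
We call $\mu$ \emph{null} if $A(\mu)=I(\mu)=0$.
\end{Def}

\begin{Def}
Let $\sigma$ be the action selector on $\R^{2n}$ (see Section 5). For a compact set $X$, let $c_\sigma(X)$ be the supremum of the numbers $b\geq0$ with the following property: for some $C>0$, every neighborhood of $X$ contains the support of a smooth function $0\leq K\leq C$ with $\sigma(K)\geq b$.
\end{Def}

\noindent\textbf{Theorem B.} \emph{Let $\Sigma=H^{-1}(0)\subset\R^{2n}$ be a closed regular level without null measures. Then every $\phi\in\Ham_c(\R^{2n})$ with $\|\phi\|<c_\sigma(\Sigma)$ has a leafwise intersection point on $\Sigma$.}

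\begin{Rmk}
Theorem B has no contact hypothesis. It includes the restricted case, in which $A(\mu)$ never vanishes. The number $c_\sigma$ is monotone under inclusion. It is positive on stable closed coisotropic submanifolds \cite{Gi}, \cite[Lemma 3.1 and Remark 3.2]{Gu}, in particular on hypersurfaces of contact type and on $T_{Cl}$. By Corollary \ref{cor}, the assumption on null measures cannot be dropped.
\end{Rmk}

\subsection{Idea of the proofs}
Existence proofs produce leafwise intersection points on hypersurfaces close to $\Sigma$ and then pass to the limit. For this one needs a bound on the length of the characteristic arcs involved. We arrange that these lengths tend to infinity.

We start from $S$ and a $C^\infty$-small map with two leafwise intersection points. Each of the two leaves is placed in a three-torus of closed leaves, with angles $(t,\theta,s)$, on which the characteristic direction is $\p_t$. The circle in the direction $\p_\theta$ has zero action, but it runs through a handle attached to $S$. Therefore a primitive of $\om$ that is defined only near the hypersurface can be positive on $\p_\theta$. This allows us to turn the characteristic direction on the torus from $\p_t$ to $\p_\theta$ through hypersurfaces of contact type.

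Meanwhile $\phi$ is made to shift $t$ and to send an $s$-circle to a circle that also winds once in $\theta$. As the direction turns, the leafwise intersection points run around the $s$-circle infinitely often. At the last moment they are gone, because the leaves no longer move in $t$. Two first integrals rule out new intersection points near the torus. The uncontrolled leaves near the handle are displaced by $\phi$.

For Theorem B we bound both the action and the index of the approximate solutions. If their lengths diverge, they converge to a null measure.

\subsection{History and related results}
For $C^1$-small maps, existence on any closed coisotropic submanifold is due to Moser \cite{M} and Banyaga \cite{B}. Ziltener \cite{Z2} extended it to $C^0$-small flows. For Hofer-small maps the restricted case was studied by Ekeland--Hofer \cite{EH} and Hofer \cite{H}, and in more general ambient manifolds by Ginzburg \cite{Gi}, Albers--Frauenfelder \cite{AF} and G\"urel \cite{Gu}. Ziltener \cite{Z1} treated the case in which the leaves form a fibration.

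The closest earlier work is that of Ginzburg and G\"urel \cite{GG}. In every dimension $2n\geq4$ they found a single hypersurface on which a sequence of maps with Hofer norms tending to zero has no leafwise intersection points. We take from them the plan of starting with the round sphere and destroying two intersection points. Their example is built with plugs and is not of contact type, and our mechanism is different. The proof of Theorem B follows the scheme of \cite{Gu}, with the index added. The use of invariant measures to detect the contact type condition goes back to Sullivan and McDuff, see \cite{Mc}.

\section{Preliminaries}

We use the neighborhood theorems for isotropic and coisotropic submanifolds \cite{MS}, in their relative and parametric forms. The isotropic one says that an isomorphism between the symplectic normal bundles of two isotropic embeddings of a compact manifold is induced by a symplectomorphism of neighborhoods. The \emph{action} of a loop in $\R^{2n}$ is the integral of $\lambda_0$ over it, or of any other global primitive of $\om$.

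The first lemma is the standard corrugation device, cf.\ \cite{Gr}.

\begin{Lemma}\label{lem:corr}
Let $a,b$ be real functions and $t$ an $\R/\Z$-valued function on a manifold, and let $N$ be a positive integer. The map
$$
\zeta_N(a,b,t)=\frac1{\sqrt{4\pi N}}\Big((b+a)e^{2\pi iNt},\,(b-a)e^{-2\pi iNt}\Big)\in\C^2
$$
pulls $\lambda_0$ back to $ab\,dt$.
\end{Lemma}
\begin{proof}
The pull-back is $\frac14\big((b+a)^2-(b-a)^2\big)dt$.
\end{proof}

\begin{Lemma}\label{lem:graph}
Let $\Sigma$ be a closed hypersurface transverse to a Liouville vector field $Y$. Identify a collar of $\Sigma$ with $\Sigma\times(-\delta,\delta)$ by the flow of $Y$, and let $\mathrm{pr}$ be the projection to $\Sigma$. Let $C$ be a compact subset of the collar on which $\mathrm{pr}$ is injective, and let $\Sigma'$ be a germ of a hypersurface along $C$, transverse to $Y$. Let $C'\subset C$ be the set of points at which the germs of $\Sigma'$ and $\Sigma$ differ. Then some graph over $\Sigma$ coincides with $\Sigma'$ near $C$. Its height function can be supported in any neighborhood of $\mathrm{pr}(C')$, with size arbitrarily close to the maximal height of $C$.
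\end{Lemma}
\begin{proof}
The map $\mathrm{pr}|_{\Sigma'}$ is a local diffeomorphism and is injective on $C$, hence near $C$. So $\Sigma'$ is the graph of a function defined near $\mathrm{pr}(C)$ and vanishing near $\mathrm{pr}(C\setminus C')$. Multiply this function by a cutoff function.
\end{proof}

The next lemma is an elementary case of Gromov's $h$-principle for subcritical isotropic embeddings \cite{Gr}.

\begin{Lemma}\label{lem:loops}
Let $\xi\subset\R^{2n}$, $n\geq3$, be a finite union of disjoint embedded circles, and let $J\subset\xi$ consist of one closed arc in each circle. Let $e_0,e_1$ be germs along $\xi$ of symplectic embeddings into $\R^{2n}$ that agree near $J$. Assume that on each circle $e_0$ and $e_1$ have the same action, and that the loops $de_0$ and $de_1$ in $\Sp(2n)$ are homotopic. Let $V$ be an open set in which the restrictions of $e_0$ and $e_1$ to $\overline{\xi\setminus J}$ are homotopic with fixed end points. Then there is $\psi\in\Ham_c(V)$ with $\psi\circ e_0=e_1$ near $\xi$.
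\end{Lemma}
\begin{proof}
By general position there is an isotopy of embeddings $j_\tau$ from $e_0|_\xi$ to $e_1|_\xi$ that is stationary near $J$ and for $\tau$ near $0$ and $1$, and whose moving part stays in $V$. On each circle pick a short stationary arc outside $J$. Around its image pick a Darboux chart in $V$ of the form $\C\times\C^{n-1}$, which the loops $j_\tau$ meet only in this arc and in which the arc lies in the first factor.

Add to $j_\tau$ the corrugation $\beta(s)\,\zeta_N(a(\tau),b(\tau),s)$ in the second factor. Here $\beta$ is a bump function of the arc parameter $s$, and $b$ equals $1$ on $\supp a$ and vanishes near $\tau=0,1$. For large $N$ this is still an isotopy of embeddings, and the action changes by $a(\tau)\int\beta^2ds$. We choose $a$ so that the action of each circle becomes independent of $\tau$.

Then $j_\tau^*\,\om(\p_\tau j_\tau,\cdot)$ is exact, with a primitive vanishing near $J$. So $j_\tau$ is induced by a Hamiltonian isotopy that is supported in $V$ and is the identity near $e_0(J)$. Let $\psi_1$ be its time-one map.

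The germ $\chi=\psi_1e_0e_1^{-1}$ fixes $e_1(\xi)$ pointwise and is the identity near $e_1(J)$. Along each circle, $d\chi$ is a contractible loop in $\Sp(2n)$ that fixes the tangent vector of the circle. Since $\R^{2n}\setminus\{0\}$ is $2$-connected, this loop contracts, relative to $e_1(J)$, among loops fixing the tangent vector. By the isotropic neighborhood theorem, $\chi$ is joined to the identity by symplectic germs that fix $e_1(\xi)$ pointwise and are the identity near $e_1(J)$. This isotopy is generated by Hamiltonians vanishing on $e_1(\xi)$ and near $e_1(J)$. Cut them off inside $V$ to extend $\chi$ to an element of $\Ham_c(V)$, and put $\psi=\chi^{-1}\psi_1$.
\end{proof}

\section{Tori of closed leaves}

From now on $n\geq7$ and $\eps>0$ are fixed, and $B(R)$ is the ball of radius $R$ about the origin.

\subsection{The initial map}
The leaves of $S$ are the Hopf circles. The relation of lying on the same Hopf circle is the compact submanifold
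$$
\HH=\{(z,e^{2\pi it}z)\mid z\in S,\ t\in\R/\Z\}\subset\R^{2n}\times\R^{2n}
$$
of codimension $2n$.

Let $F$ be supported in $B(4)$ and equal to $q_1(1+\delta q_2)$ on $B(3)$. For small $\delta>0$ the function $F|_S$ has exactly two critical points, and they are nondegenerate. They lie in the $(q_1,q_2)$-plane and have the form $(\pm r_1,r_2)$ with $r_1r_2\neq0$. In particular they lie on different Hopf circles.

Let $\phi_0$ be the time-$\nu$ map of $F$, where $\nu>0$ is small and $\|\phi_0\|<\eps/2$. On $B(2)$ we have $\phi_0(z)=z+\nu X_F(z)$. This map strictly decreases $p_1$, so it has no fixed point in $B(2)$.

\begin{Lemma}\label{lem:two}
For small $\nu$ the graph of $\phi_0$ meets $\HH$ in exactly two points $(x_1,y_1)$ and $(x_2,y_2)$, and it does so transversally. The points $x_1,x_2$ lie in $S\cap\C^2$ on different Hopf circles.
\end{Lemma}
\begin{proof}
The equation $\phi_0(z)=e^{2\pi it}z$ on $S$ forces $t=O(\nu)$ modulo $\Z$. With $t=\nu t'$ it reads $X_F(z)=\nu^{-1}(e^{2\pi i\nu t'}-1)z$. At $\nu=0$ this is the Lagrange equation $X_F(z)=2\pi it'z$ for the critical points of $F|_S$, and its two solutions are regular. Apply the implicit function theorem. By uniqueness the solutions are fixed by the group $U(n-2)$ acting on the last $n-2$ coordinates.
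\end{proof}

Write $x_i=e^{2\pi it_i}y_i$. Then $t_i\neq0$ in $\R/\Z$.

Let $\Pi\cong\C^3$ be the span of the coordinates $z_3,z_4,z_5$, and let $S_\Pi=S\cap\Pi$. On $S_\Pi$ the maps $\phi_0^{\pm1}$ are translations by $\mp\nu$ in the direction $p_1$, so they move $S_\Pi$ off $S$. Let $Q$ be the set of points at distance at most $\delta'<\eps$ from $S_\Pi$. We take $\delta'$ so small that $Q$ is a tubular neighborhood missing $\C^2$ and
\begin{equation}\label{eq:Q}
\phi_0(Q),\quad\phi_0^{-1}(Q),\quad S\cup Q\qquad\text{are pairwise disjoint.}
\end{equation}
The set $Q$ is invariant under the Hopf action. Put
$$
\RR=\HH\cup(Q\times Q).
$$
Suppose that a closed hypersurface coincides with $S$ outside the interior of $Q$. Each of its leaves is then either a Hopf circle missing $Q$ or a subset of $Q$. So any two points on a common leaf form a pair in the compact set $\RR$.

Finally, choose balls $O_i$ about $x_i$ such that $O_1,O_2,\phi_0(O_1),\phi_0(O_2)$ are disjoint from each other and from $Q\cup\phi_0^{\pm1}(Q)$.

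\subsection{Passing the tori through a handle}
Let $\T=(\R/\Z)^3$, with coordinates $(t,\theta,s)$, be the zero section of $T^*\T\times\C^{n-3}$. We denote the momenta by $(h,u,v)$, the last coordinate by $w$, and the form $\lambda_0$ on $\C^{n-3}$ by $\lambda_w$. The symplectic form on this model is $d\Lambda$, where
$$
\Lambda=(1+h)\,dt+u\,d\theta+v\,ds+\lambda_w .
$$

\begin{Prop}\label{prop:tori}
There are a hypersurface $\Sigma_0\cong S^1\times S^{2n-2}$ that coincides with $S$ outside the interior of $Q$, a primitive $\lambda$ of $\om$ on $\R^{2n}$ that vanishes nowhere on the characteristic line of $\Sigma_0$, a closed $1$-form $\vartheta$ near $\Sigma_0$, and symplectic embeddings $E_1,E_2$ of a neighborhood of $\T$ into $\R^{2n}$ with disjoint images, such that:
\begin{enumerate}[\rm(a)]
\item $E_i^{-1}(\Sigma_0)=\{h=0\}$, $E_i^*\lambda=\Lambda$ and $E_i^*\vartheta=d\theta$.
\item The torus $\T_i=E_i(\T)$ lies in the $\eps$-neighborhood of $S\cap\C^5$. On $\T$ we have $E_i(t,0,0)=e^{2\pi it}y_i$. The circle $\xi_i=E_i\big(\T\cap\{t=t_i,\ \theta=0\}\big)$ through $x_i$ lies in $O_i$.
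\item Along the $\theta$-circles of $\T$, the loop $dE_i$ is contractible in $\Sp(2n)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose loops $\gamma_i:\R/\Z\to S\cap\C^5$ with $\gamma_i(0)=y_i$ and $\gamma_i^{-1}(S_\Pi)=[\frac13,\frac23]$ whose projections to $\C P^{n-1}$ are disjoint embedded loops. The maps $\iota_i(t,\theta)=e^{2\pi it}\gamma_i(\theta)$ are disjoint embeddings of a two-torus into $S$, and
$$
\iota_i^*\lambda_0=dt+\lambda_0(\dot\gamma_i)\,d\theta .
$$
We call $\{\frac13\leq\theta\leq\frac23\}$ the \emph{band}. It is the part of the torus that is mapped to $\Pi$.

\smallskip\noindent\emph{The handle.}
Choose an embedded arc $\ell$ in $\Pi\cap\mathrm{int}\,Q$ that lies outside the ball bounded by $S_\Pi$, except for its end points. We require that $\ell$ is radial near its end points, that these miss the two tori, and that $\int_\ell\lambda_0=0$.

Attach a Weinstein $1$-handle \cite{W} to this ball at the end points of $\ell$. By the isotropic neighborhood theorem, a neighborhood of the union of the ball and the core embeds symplectically into $\Pi$, by the identity near the ball and with the core going to $\ell$. The Liouville form of the handle vanishes on the core and $\int_\ell\lambda_0=0$, so this form differs from $\lambda_0$ by an exact form. After shrinking the neighborhood, it extends to a primitive $\lambda'$ of $\om$ on $\Pi$ that equals $\lambda_0$ near the ball.

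On $\C^n=\Pi\times\Pi^\perp$ put $\lambda=\lambda'+\lambda_0|_{\Pi^\perp}$, and let $Y$ be its Liouville vector field. Then $\lambda=\lambda_0$ near $S$, and near $\ell$ the form $\lambda$ is Weinstein's model of a $1$-handle in dimension $2n$. The handle can be taken arbitrarily thin. Surgery thus gives a hypersurface $\Sigma_*\cong S^1\times S^{2n-2}$ transverse to $Y$, which differs from $S$ only in a small neighborhood of $\ell$ inside $Q$. It contains both tori, and $\Sigma_*\cap\Pi\cong S^1\times S^4$.

\smallskip\noindent\emph{The tori.}
A Hopf circle of the band is contractible in $S_\Pi$ away from the feet of the handle. So we can contract it to a point, move the point once through the handle, and expand it again. This gives maps $f_i^0$ from the band to $\Sigma_*\cap\Pi$ that equal $\iota_i$ near the boundary of the band and whose $\theta$-paths pass once through the handle. The target has dimension five, so we may assume that $f_1^0$ and $f_2^0$ are disjoint embeddings.

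Choose a function $b_i(\theta)$ with $\int_0^1b_i\,d\theta=0$ that equals $\lambda_0(\dot\gamma_i)$ outside a compact subset of $(\frac13,\frac23)$. On the band write
$$
dt+b_i\,d\theta-(f_i^0)^*\lambda'=a_1\,dt+a_2\,d\theta .
$$
The functions $a_1,a_2$ are supported in the interior of the band. Let $\beta$ be a function supported there and equal to $1$ on their supports. Since $n\geq7$, the space $\Pi^\perp$ contains a copy of $\C^4$. Define
$$
f_i=\big(f_i^0,\ \zeta_N(a_1,\beta,t),\ \zeta_N(a_2,\beta,\theta)\big)\in\Pi\times\C^4
$$
on the band, and $f_i=\iota_i$ elsewhere. By Lemma \ref{lem:corr},
\begin{equation}\label{eq:form}
f_i^*\lambda=dt+b_i(\theta)\,d\theta .
\end{equation}
In particular $f_i$ is isotropic.

The hypersurface $(\Sigma_*\cap\Pi)\times\Pi^\perp$ is transverse to $Y$ along $\Sigma_*\cap\Pi$. Near this set it is therefore a graph over $\Sigma_*$. As $N\to\infty$, the map $f_i$ converges uniformly to $f_i^0$ on the band. Hence for large $N$ the maps $f_1,f_2$ are disjoint embeddings into a thin collar of $\Sigma_*$, they send the band into $\mathrm{int}\,Q$, and the projection to $\Sigma_*$ is injective on the union of their images.

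The symplectic normal bundles of $\iota_i$ and $f_i$ coincide outside the band. The only obstruction to extending this identification over the band is a relative first Chern class. It vanishes, because the sum of either normal bundle with the complexified tangent bundle of the torus is the trivial bundle $\C^n$, compatibly along the boundary of the band. So there is a symplectomorphism $e_i$ between neighborhoods of the tori with $e_i\iota_i=f_i$ that is the identity near the closure of the complement of the band.

Along the image of $f_i$, the hypersurface germ $e_i(S)$ has characteristic direction $\p_tf_i$. By \eqref{eq:form} we have $\lambda(\p_tf_i)=1$, so this germ is transverse to $Y$. Lemma \ref{lem:graph} gives a graph $\Sigma_0$ over $\Sigma_*$ that coincides with $e_i(S)$ near the image of $f_i$, and with $S$ outside $\mathrm{int}\,Q$. Let $\vartheta$ be a closed form near $\Sigma_0$ dual to the belt sphere of the handle, normalized to have integral $1$ over the $\theta$-circles of the $f_i$.

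\smallskip\noindent\emph{The charts.}
A neighborhood of the projection of $\gamma_i$ in $\C P^{n-1}$ is symplectomorphic to a neighborhood of the zero section in $T^*S^1\times\C^{n-2}$. Over it the Hopf bundle has a section extending $\gamma_i$. The coisotropic neighborhood theorem then gives symplectic coordinates $(t,h,\theta,u,z')$, $z'\in\C^{n-2}$, near the image of $\iota_i$, in which $S=\{h=0\}$. We transport them by $e_i$.

In a small ball of $\C^{n-2}$ choose an embedded loop of zero action through the origin. Choose coordinates $(s,v,w)\in T^*S^1\times\C^{n-3}$ near it, with the origin at $s=0$. This defines $E_i$. If the ball and the domain of $E_i$ are small enough, then (b) holds, the images are disjoint, and $E_i^{-1}(\Sigma_0)=\{h=0\}$.

The map $(u,w_1)\mapsto(u-\pi k|w_1|^2,e^{2\pi ik\theta}w_1)$ preserves $\Lambda$ and $h$ and fixes $\T$ pointwise. Composing $E_i$ with it changes the class of the loop in (c) by $k\in\Z=\pi_1\Sp(2n)$. So we can achieve (c).

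The periods of $E_i^*\lambda$ on the $t$-, $\theta$- and $s$-circles are $1,0,0$, and those of $E_i^*\vartheta$ are $0,1,0$. Thus $E_i^*\lambda=\Lambda+df$ for some function $f$. Replace $\lambda$ by $\lambda-d(\beta'f)$, where $\beta'$ is a cutoff function independent of $t$ and equal to $1$ near $\T$. On $\{h=0\}$ the new form takes on $\p_t$ the positive value $(1-\beta')\lambda(\p_t)+\beta'$. Adjust $\vartheta$ by an exact form in the same way, and shrink the charts. This gives (a).
\end{proof}

\section{Proof of Theorem A}

We use $E_i$ as coordinates near $\T_i$. Given a sign and a matrix $g_i\in\Sp(2n-6)$ with $\det(1-g_i)\neq0$, define a map $P_i$ near $\xi_i$ by
\begin{equation}\label{eq:P}
\begin{aligned}
t'&=\pm h, & \theta'&=\theta+s+v, & s'&=s+v, & w'&=g_iw,\\
h'&=\mp(t-t_i), & u'&=u+\theta, & v'&=v-u-\theta . &&
\end{aligned}
\end{equation}
Near $\xi_i$ the quantities $t-t_i$ and $\theta$ are small real numbers. One checks directly that $P_i$ is a symplectic embedding and that $P_i(x_i)=y_i$. Moreover, near $\xi_i$ we have $\T_i\cap P_i^{-1}(\T_i)=\xi_i$, and
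$$
P_i(\xi_i)=\T_i\cap\{t=0,\ \theta=s\}.
$$

We change $\phi_0$ in Steps 1 and 2 and the hypersurface in Step 3. Step 4 shows that no leafwise intersection point remains. The map is changed only by conjugations and by arbitrarily $C^\infty$-small Hamiltonian perturbations, all supported in $B(3)$, so its Hofer norm stays below $\eps$. We always call the current map $\phi$, and we preserve the property
\begin{equation}\label{eq:dagger}
\mathrm{graph}(\phi)\cap\RR=\{(x_1,y_1),(x_2,y_2)\}.
\end{equation}
It holds for $\phi_0$ by Lemma \ref{lem:two} and \eqref{eq:Q}. Since $\RR$ is compact, it survives small perturbations that do not change $\phi$ near $x_1$ and $x_2$.

\medskip
\noindent\textbf{Step 1.} After a conjugation, $\phi=P_i$ near $x_i$, for suitable signs and matrices $g_i$.

\begin{proof}
Write $Z=(\theta,s,u,v,w)$ and center the coordinates at $x_i$ and at $y_i$. Near $(x_i,y_i)$ the set $\RR$ is the linear subspace $\{h=h'=0,\ Z=Z'\}$. Call $L\in\Sp(2n)$ \emph{regular} if its graph is transverse to this subspace. By Lemma \ref{lem:two}, $d\phi_0(x_i)$ is regular. We claim that every regular $L$ is joined to some $dP_i(x_i)$ by a path of regular maps.

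After a small perturbation, $h(L\p_t)\neq0$, or equivalently $h(L^{-1}\p_t)\neq0$. Consider the group of linear symplectic maps that multiply $h$ by a positive number and preserve the function $Z$ on $\{h=0\}$. It is connected and acts transitively on $\{h>0\}$. Multiplying by its elements on either side preserves regularity. We may therefore assume that $L\p_t=\mp\p_h$ and $L\p_h=\pm\p_t$.

Then $L$ is the direct sum of this rotation and a symplectic map $g$ of the $Z$-space, and regularity means $\det(1-g)\neq0$. The set of such $g$ has two components, distinguished by the sign of $\det(1-g)$ \cite{CZ}. The $(\theta,s,u,v)$-part of \eqref{eq:P} has no nonzero fixed vector. So both components are reached by choosing $g_i$, and the claim follows.

Along the path there is a constant $m>0$ with
\begin{equation}\label{eq:defect}
|h(X)|+|h(LX)|+|Z(LX)-Z(X)|\geq m|X|\qquad\text{for all vectors }X .
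\end{equation}
Consider a symplectic germ that fixes the origin and whose derivative there is within a small $\delta>0$ of the identity. By cutting off its generating function, we see that it agrees near the origin with a Hamiltonian diffeomorphism $\chi$ that is supported in an arbitrarily small ball and satisfies $|\chi(X)-X|\leq C\delta|X|$. Compose $\phi_0$ with one such map that makes it linear near $x_i$. Then compose with finitely many more, following the path in small steps, each supported where the previous result is linear. By \eqref{eq:defect} no new intersection with $\RR$ appears.

We obtain $\psi$, supported in arbitrarily small balls $V_i\subset\phi_0(O_i)$ about the $y_i$, such that $\psi\phi_0$ satisfies \eqref{eq:dagger} and equals $P_i$ near $x_i$. Put $\phi=\psi\phi_0\psi^{-1}$. It agrees with $\psi\phi_0$ outside $V_1\cup V_2$ and maps $V_i$ to $\phi_0(V_i)$. Since $(y_i,\phi_0(y_i))\notin\RR$, the set $V_i\times\phi_0(V_i)$ misses $\RR$. Hence \eqref{eq:dagger} holds.
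\end{proof}

We still have $\phi^{\pm1}(Q)=\phi_0^{\pm1}(Q)$ and $\phi(O_i)=\phi_0(O_i)$, and $\phi$ has no fixed point in $B(2)$.

\medskip
\noindent\textbf{Step 2.} After small perturbations and a conjugation, $\phi=P_i$ near all of $\xi_i$, and $\T_i\cap\phi^{-1}(\T_i)=\xi_i$.

\begin{proof}
Put $\xi=\xi_1\cup\xi_2$, and let $P$ equal $P_i$ near $\xi_i$. Let $J\subset J'\subset\xi$ consist of closed arcs around the $x_i$, with $J$ in the interior of $J'$, such that $\phi=P$ near $J'$. Put
$$
\alpha=\phi\big(\overline{\xi\setminus J}\big),\qquad\beta=P\big(\overline{\xi\setminus J}\big).
$$
Both sets miss $\xi$ and $\phi^{\pm1}(Q)$, because $\alpha\subset\phi_0(O_1\cup O_2)$ and $\beta\subset(S\cup Q)\cap(\T_1\cup\T_2)$ lies at $t=0$. The set $\Omega=B(2)\setminus(\phi(Q)\cup\phi^{-1}(Q))$ is simply connected, being the complement of tubular neighborhoods of two $5$-spheres. So $\alpha$ and $\beta$ are homotopic in $\Omega$ with fixed end points.

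Let $\Delta$ be the diagonal. We claim that, after perturbing $\phi$ away from $J'$, there is a compact set $D\subset\Omega\setminus\xi$ containing such homotopies and satisfying
\begin{equation}\label{eq:free}
(p,\phi^{\pm1}(p'))\notin\RR\cup\Delta\qquad\text{for all }p,p'\in D .
\end{equation}
Since $D\subset\Omega$, these pairs are never in $Q\times Q$. It remains to avoid $\HH$ and $\Delta$, which have codimension $2n$, with a family of dimension at most four. General position applies as soon as one of the two entries can be moved freely.

First let $p,p'\in\alpha\cup\beta$. The point $\phi(p')$ can be moved by perturbing $\phi$ near $p'\notin\xi$. For the pairs $(p,\phi^{-1}(p'))$ there are three cases.
\begin{itemize}
\item $p'\in\alpha$ and $p\in\beta$. Here nothing has to be moved. The point $\phi^{-1}(p')$ lies on some $\xi_i$, and the Hopf circle through it is a $t$-circle of $\T_i$ with $\theta=0$. On $\beta\cap\T_i$ we have $\theta=s\neq0$.
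\item $p'\in\alpha$ and $p\in\alpha\setminus\beta$. Then $\phi^{-1}(p)\in\xi\setminus J'$, so $p$ can be moved.
\item $p'\in\beta\setminus\alpha$. Then $\phi^{-1}(p')\notin\xi$, and this point can be moved without changing $\alpha$.
\end{itemize}
Thus \eqref{eq:free} holds on $\alpha\cup\beta$ after a generic small perturbation.

Now choose the interiors of the homotopies generically. They then miss $\xi$, and \eqref{eq:free} holds for all pairs of points with different parameters. For $p=p'$, condition \eqref{eq:free} can fail only if $p$ is one of the points $x_i,y_i$, by \eqref{eq:dagger} and the absence of fixed points. A generic homotopy misses these four points. This proves the claim.

Let $V\subset\Omega\setminus\xi$ be an open neighborhood of $D$ on which \eqref{eq:free} still holds. We apply Lemma \ref{lem:loops} to $e_0=\phi$ and $e_1=P$. By Proposition \ref{prop:tori}(a) we have $\lambda=dt$ on $\T_i$. So the circles $\xi_i$, $\phi(\xi_i)$ and $P(\xi_i)$ all have zero action. The loop $d\phi$ along $\xi_i$ is contractible, because $\phi$ is defined on all of $\R^{2n}$. In the chart $E_i$ the derivative of $P_i$ is constant, and $P_i(\xi_i)$ differs in homology from $\xi_i$ by a $\theta$-circle. So the loop $dP$ along $\xi_i$ is contractible by Proposition \ref{prop:tori}(c). We obtain $\psi\in\Ham_c(V)$ with $\psi\phi=P$ near $\xi$.

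Replace $\phi$ by $\psi\phi\psi^{-1}$. Since $V$ misses $\xi$, the new map equals $P$ near $\xi$. By \eqref{eq:free}, $V$ is disjoint from $\phi^{\pm1}(V)$. So the new map sends $V$ to $\phi(V)$, sends $\phi^{-1}(V)$ to $V$, and agrees with the old map elsewhere. By \eqref{eq:free} and the symmetry of $\RR$, property \eqref{eq:dagger} persists.

Near $\xi_i$ we now have $\T_i\cap\phi^{-1}(\T_i)=\xi_i$. As $2\dim\T_i<2n$, a last small perturbation away from $\xi$ removes all other points of this intersection.
\end{proof}

The map $\phi$ is now fixed.

\medskip
\noindent\textbf{Step 3.} Construction of $\Sigma_\tau$ and proof of (i) and (ii).

\begin{proof}
Fix $c>0$ so small that $\lambda+c\vartheta$ vanishes nowhere on the characteristic line of $\Sigma_0$. In the charts, the Liouville vector fields of $\lambda$ and $\lambda+c\vartheta$ are
$$
Y_0=(1+h)\p_h+u\p_u+v\p_v+\tfrac12w\cdot\p_w\qquad\text{and}\qquad Y_c=Y_0+c\p_u .
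$$
Let $\rho(v,w)$ be a function with values in $[0,1]$ and small support, which takes the value $1$ only at the origin and has a nondegenerate maximum there. Then $|Y_0\rho|\leq C(1-\rho)$ for some constant $C$. Let $\chi_0:\R\to[0,1]$ be supported in $(-1,1)$, equal to $1$ near $0$, and such that $r\chi_0'(r)\leq0$. Put $\chi(r)=\chi_0(r/\kappa)$, where $\kappa>0$ is small. Set
$$
r=u-ch,\qquad G_\tau=h+\frac\tau c\,\rho(v,w)\,\chi(r)\,r .
$$
We obtain $\Sigma_\tau$ from $\Sigma_0$ by replacing $\{h=0\}$ with $\{G_\tau=0\}$ in both charts. In the coordinates $(t,\theta,s,r,h,v,w)$ this is the graph $h=-\tau\rho\chi r/c$. It differs from $\{h=0\}$ only in a small neighborhood of $\T_i$. So the $\Sigma_\tau$ are embedded and diffeomorphic to $\Sigma_0$, and (i) holds.

Using $Y_0r=r-c$ and $Y_cr=r$, we find that on $\{G_\tau=0\}$
\begin{align*}
Y_cG_\tau&=1+\frac\tau c\,\rho\,r^2\chi'+\frac\tau c\,\chi\,r\,Y_0\rho,\\
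Y_0G_\tau&=1-\tau\rho\chi-\tau\rho\,r\chi'\Big(1-\frac rc\Big)+\frac\tau c\,\chi\,r\,Y_0\rho .
\end{align*}
The first expression is $1+O(\kappa)$. Hence for small $\kappa$ every $\Sigma_\tau$ is of contact type, with primitive $\lambda+c\vartheta$. If $\kappa<c$ and $C\kappa\leq c$, the second expression is at least
$$
1-\tau\rho\chi-\tau\chi(1-\rho)=1-\tau\chi\geq1-\tau .
$$
So for $\tau<1$ the global primitive $\lambda$ shows that $\Sigma_\tau$ is of restricted contact type.
\end{proof}

\noindent\textbf{Step 4.} If $\supp\rho$ and $\kappa$ are small enough, then $\phi$ has no leafwise intersection point on $\Sigma_1$.

\begin{proof}
Let $\GG_i\supset\T_i$ be the part of $\Sigma_1$ in the chart $E_i$ where $|r|\leq\kappa$ and $(v,w)\in\supp\rho$. The complement of $\GG_1\cup\GG_2$ in $\Sigma_1$ is an open subset of $\Sigma_0$. It is obtained from $\Sigma_0$ by removing a union of $t$-circles, so it is a union of leaves of $\Sigma_0$. By \eqref{eq:dagger}, a leafwise intersection point in this complement would be $x_1$ or $x_2$. But these points lie in $\GG_1\cup\GG_2$. It also follows that each $\GG_i$ is a union of leaves of $\Sigma_1$.

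Suppose therefore that $x\in\GG_i$ and that $\phi(x)$ lies on the leaf through $x$. Then both points are close to $\T_i$. By Step 2 and compactness, we may assume that $x$ is so close to $\xi_i$ that $\phi(x)=P_i(x)$ and that $x$ and $\phi(x)$ have different $t$-coordinates.

The leaves in $\GG_i$ are orbits of the Hamiltonian $G_1$, which does not depend on $\theta$ or $s$. So $u$ and $v$ are constant on leaves. By \eqref{eq:P}, the equation $u'=u$ gives $\theta=0$ at $x$, and then $v'=v$ gives $u=0$. On $\Sigma_1$ we have $u=r+ch=r(1-\rho\chi)$. Thus at $x$ either $\rho\chi=1$ or $r=0$.

\emph{Case $\rho\chi=1$.} Here the function $\rho\chi$ is at its maximum, so its differential vanishes and
$$
dG_1=dh+\frac{dr}c=\frac{du}c .
$$
This holds along the whole $\theta$-circle through $x$, which is therefore the leaf through $x$. The coordinate $t$ is constant on this leaf, so the leaf does not contain $\phi(x)$. This is a contradiction.

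\emph{Case $r=0$.} Then $h=0$ as well. Along the set $\{r=h=0\}$ we have
$$
dG_1=(1-\rho)\,dh+\frac\rho c\,du .
$$
So the leaf through $x$ moves only in $t$ and $\theta$, and $s$ and $w$ are constant on it. By \eqref{eq:P}, $s'=s$ gives $v=0$, and $g_iw=w$ gives $w=0$. Hence $\rho\chi=1$ at $x$, and we are back in the first case.
\end{proof}

This completes the proof of Theorem A. \hfill$\square$

\begin{Rmk}
On $\T_i\subset\Sigma_\tau$ the characteristic direction is $(1-\tau)\p_t+\frac\tau c\p_\theta$. For $\tau<1$, every leafwise intersection point on $\T_i$ therefore needs a characteristic arc whose length is at least of order $(1-\tau)^{-1}$. For $\tau=1$ the leaves in $\T_i$ are the $\theta$-circles. They have zero action. They also have zero mean index, by Proposition \ref{prop:tori}(c) and because $G_1-u/c$ vanishes to third order along $\T_i$. So they carry null measures.
\end{Rmk}

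\section{Proof of Theorem B}

The action of a $1$-periodic orbit $\gamma$ of a compactly supported Hamiltonian $F$ is $\int_\gamma\lambda_0+\int_0^1F_t(\gamma(t))\,dt$. The set of these actions has measure zero. We use the following standard properties of the action selector for Hamiltonians $F\geq0$, see \cite{FS,Gi,Gu}.
\begin{enumerate}[(S1)]
\item The selector $\sigma$ is monotone, $C^0$-continuous and invariant under time reparametrization, and $0\leq\sigma(F)\leq\int_0^1\max F_t\,dt$.
\item If $\sigma(F)>0$, then $\sigma(F)$ is the action of a $1$-periodic orbit whose linearized flow satisfies $|\rot|\leq C_n$, where $C_n$ depends only on $n$.
\end{enumerate}
Property (S2) expresses that $\sigma(F)$ is a limit of actions of orbits of Conley--Zehnder index $\pm n$ of nondegenerate perturbations of $F$. We also use that $\rot$ is a quasimorphism on the universal cover of $\Sp(2n)$ \cite{BG}. Thus the functions $R_T(x)=\rot(d\phi_H^t(x))_{0\leq t\leq T}$, defined for $x$ near $\Sigma$, satisfy
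\begin{equation}\label{eq:quasi}
\big|R_{T+T'}(x)-R_T(x)-R_{T'}(\phi_H^T(x))\big|\leq C_n ,
\end{equation}
after enlarging $C_n$. In particular the limit defining $I(\mu)$ exists.

\medskip
\noindent\textbf{Proof of Theorem B.}
Choose $b$ with $\|\phi\|<b<c_\sigma(\Sigma)$, and a Hamiltonian $F$ for $\phi$ of Hofer length less than $b$. Subtract $\min F_t$ on a large ball and cut off outside it. This does not change $\phi$ near $\Sigma$, and it lets us assume that $F\geq0$ and $\int_0^1\max F_t\,dt<b$.

By the definition of $c_\sigma$ and by monotonicity, there are a constant $C$ and functions $K_j=f_j(H)$, supported in the collar $\{|H|<1/j\}$ of $\Sigma$, with $0\leq K_j\leq C$ and $\sigma(K_j)\geq b$. For $a\in[0,1]$ let $F_{j,a}$ be the Hamiltonian that runs first $aK_j$ and then $F$. By (S1) the function $a\mapsto\sigma(F_{j,a})$ is continuous, less than $b$ at $a=0$, and at least $b$ at $a=1$. So for some $a_j$ its value lies in $(0,b)$ and is not the action of an orbit of $F$.

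The orbit given by (S2) must then start at a point $x_j\in\supp K_j$. It consists of an arc of the flow of $H$ from $x_j$, of signed duration $\eta_j=a_jf_j'(H(x_j))$, followed by a trajectory of $F$. Hence
$$
\phi\big(\phi_H^{\eta_j}(x_j)\big)=x_j,\qquad H(x_j)\to0 .
$$
If a subsequence of the $\eta_j$ is bounded, we pass to the limit and obtain a leafwise intersection point on $\Sigma$.

Suppose instead that $T_j=|\eta_j|\to\infty$. Let $x_j'$ be the initial point of the arc with respect to the forward flow of $H$, and let $\mu_j$ be the normalized time measure on the arc. A subsequence of the $\mu_j$ converges to an invariant probability measure $\mu$ on $\Sigma$. We show that $\mu$ is null.

The total action of the orbit lies in $(0,b)$. The contribution of the trajectory of $F$ is bounded independently of $j$, and $0\leq a_jK_j\leq C$. So $T_j\int\lambda_0(X_H)\,d\mu_j$ is bounded, and $A(\mu)=0$.

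The linearized flow of $a_jf_j(H)$ along the arc is the product of the linearized flow of $H$ with a path of the form $1+tN$, where $N$ is nilpotent of rank at most one. Such a path is conjugate by a unitary map to a path of shears in one complex line, so it has $|\rot|\leq\frac14$. The contribution of the trajectory of $F$ to $\rot$ is again bounded. By (S2) and the quasimorphism property, $R_{T_j}(x_j')$ is bounded.

Fix $T>0$. Cut the arc into pieces of duration $T$, apply \eqref{eq:quasi}, and average over the position of the first cut. This gives
$$
\Big|\int R_T\,d\mu_j-\frac T{T_j}R_{T_j}(x_j')\Big|\leq C_n+o(1)\qquad(j\to\infty).
$$
Hence $|\int R_T\,d\mu|\leq C_n$ for every $T$, and so $I(\mu)=0$. Thus $\mu$ is null, contrary to the hypothesis. \hfill$\square$

\end{document}
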